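# Weak KPZ Universality for Growth Models with Nonlinear Smoothing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove convergence to the KPZ equation for weakly asymmetric lattice growth models on the circle with a nonlinear smoothing mechanism, started from any continuous profile. The Gaussian noise may have finite-range spatial correlations, so that in general no invariant measure is known, even for the symmetric dynamics. The coefficients of the linearised equation are correlated with the noise. We handle them by freezing the slope, subtracting random counterterms and using Gaussian integration by parts. The main step shows that the exponentiated solution map becomes affine in the limit.

## 1 Introduction

For $L\in\mathbb N$ and $\theta=L^{-1/2}$, we consider the interface model
$$dh(t,x)=\sum_{y=x\pm1}(V+\theta F)\big(h(t,y)-h(t,x)\big)\,dt+\sigma*dB(t,x),\qquad x\in\mathbb Z_L=\mathbb Z/L\mathbb Z,\tag{1.1}$$
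where the $B(\cdot,x)$ are independent Brownian motions. The odd function $V$ smooths the interface and the even function $F$ describes lateral growth. The weak universality conjecture predicts that on diffusive scales $\theta h$ is described by the KPZ equation
$$\partial_tH=\nu\,\partial_x^2H+\lambda(\partial_xH)^2+\xi\qquad\text{on }(0,\infty)\times\mathbb T,\tag{1.2}$$
with $\xi$ a space-time white noise. We prove this under Assumption 1.1 below.

Since the first result of this kind [BG97], which uses an exact microscopic Cole–Hopf transform, two general methods have emerged. The pathwise method [HQ18, HX19, KWX24] allows general $F$ and coloured noise. It expands around the solution of a linear equation, and so requires linear smoothing.

The method of energy solutions [GJ14, GP18] allows nonlinear smoothing but rests on explicit invariant measures. The closest result to ours is [DGP17]. There the noise is white, the asymmetry is tied to $V$ so that product measures are preserved, and the system starts in equilibrium. Ginzburg–Landau models with more general nonlinearities are treated in [Yan25, Yan26], to our knowledge again with invariant product measures. Without such measures, [Yan24] treats ASEP with an additional drift of lower order than its asymmetry, and [AC24] treats nonlinear growth rules with small noise.

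We know of no previous derivation of (1.2) with nonlinear smoothing and noise of order one that does without an explicit invariant measure.

### 1.1 Freezing the correlated coefficient

**Assumption 1.1** (structure of the model). The function $V$ is odd and $F$ is even. Both are smooth, with bounded derivatives of every order $\ge1$, and $\Lambda^{-1}\le V'\le\Lambda$ for some $\Lambda$. The kernel $\sigma\colon\mathbb Z\to\mathbb R$ has finite support and $\sum\sigma=1$.

Linearising (1.1) produces the diffusion coefficient $V'(\nabla h)$, which is a function of the driving noise. Clozeau and Singh [CS26] renormalise singular SPDEs with such correlated coefficients by means of two ideas.

1. Objects are built for a frozen parameter, together with their parameter derivatives, and the correlated value is inserted afterwards. Counterterms thereby become random functions. For quasilinear SPDEs, parametric families go back to [OW19].
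2. The resulting objects lie in no finite Wiener chaos, and their moments are bounded by Gaussian integration by parts.

We too use a frozen parameter, namely the slope. Let $\hat h^p$ solve (1.1) with $\theta=0$ and $\hat h^p(0,x)=px$, and set $\hat u^p(t,x)=\hat h^p(t,x+1)-\hat h^p(t,x)$.

**Proposition 1.2** (effective coefficients). *For $f\in\{V,F\}$ and $|p|\le1$, the limit $\bar f(p)=\lim_{L\to\infty}\mathbb Ef(\hat u^p(L,0))$ exists and is smooth in $p$. Moreover $\bar V$ is odd and $\Lambda^{-1}\le\bar V'\le\Lambda$.*

We set
$$\nu=\bar V'(0),\qquad\lambda=\bar F''(0),\qquad\beta=\lambda/\nu,\qquad\Phi(y)=\int_0^ye^{\beta y'}dy'.$$

The new ingredient is to homogenise the *second variation* of the solution map. After subtracting a random counterterm, a law of large numbers shows that the second derivative of $\Phi(\theta h(t))$ with respect to $\Phi(\theta h(0))$ is negligible (Lemma 5.2). This replaces the second-order Boltzmann–Gibbs principle, and the divergent constant never has to be computed.

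Several tools are borrowed. Expansions around tilted dynamics appear in [AD24], and the homogenisation of higher variations in [AFK20]. We use integration by parts through the Gaussian Poincaré inequality, in the spirit of [GNO20, LOTT24]. For the random walk attached to the linearised equation, see [GOS01].

### 1.2 Main result

We couple all systems through $B(L^2t,x)=L^{3/2}\xi\big([0,t]\times[\tfrac xL,\tfrac{x+1}L)\big)$. The Cole–Hopf solution of (1.2) with initial condition $H_0$ is $H=\Phi^{-1}(Z)$, where $Z$ is the mild Itô solution of
$$\partial_tZ=\nu\,\partial_x^2Z+(1+\beta Z)\xi,\qquad Z(0)=\Phi(H_0).$$
It is well defined since $1+\beta Z>0$ [Mue91].

**Theorem 1.3.** *Under Assumption 1.1 there are constants $C_L$ with the following property. Let $H_0\in C(\mathbb T)$, and let $h$ solve (1.1) with deterministic initial data satisfying $\max_x|\theta h(0,x)-H_0(x/L)|\to0$. Then for every $t_*<\infty$,*
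$$\sup_{t\le t_*}\max_{x\in\mathbb Z_L}\big|\theta h(L^2t,x)-C_Lt-H(t,x/L)\big|\to0$$
*in probability as $L\to\infty$.*

**Remark 1.4.** No smallness of $\Lambda-1$ is required. The choice $F(u)=\sqrt{1+u^2}$, which motivated (1.2), is included.

**Scope and outlook.** The proof uses reflection symmetry and the comparison principle throughout. It does not cover the whole line, continuous space, or superlinear $F$. It would be interesting to treat these cases.

### 1.3 Notations

Functions on $\mathbb Z_L$ are viewed as periodic functions on $\mathbb Z$. We write $f_\pm=f(\cdot\pm1)$ and
$$\nabla f=f_+-f,\qquad\nabla^-f=f-f_-,\qquad\Delta=\nabla^-\nabla,\qquad\mathsf Sf=f+f_-.$$
The norm $\|\cdot\|_2$ is taken over one period for periodic functions and over $\mathbb Z$ otherwise. The norm of $L^q(\Omega)$ is $\|\cdot\|_{L^q}$.

Let $\mathsf A_\ell f(x)$ be the average of $f$ over $[x-\ell,x+\ell]$. Set $\mathsf I_\ell f=\tilde f-\mathsf A_\ell\tilde f$, where $\nabla\tilde f=f$. With $I$ ranging over intervals,
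$$\nabla\mathsf I_\ell f=f-\mathsf A_\ell f,\qquad\|\mathsf I_\ell f\|_\infty\le\max_{|I|\le\ell}\Big|\sum_If\Big|.\tag{1.3}$$

We fix the scales
$$\varepsilon=L^{-1/20},\quad r=\lfloor L^{2/5}\rfloor,\quad\rho=L^{9/20},\quad\tau=L^{-1/200},\quad T=\tau L^2,$$
and write $\mathsf A=\mathsf A_r$, $\mathsf I=\mathsf I_r$. Note that $r/\rho\le\theta\rho=\varepsilon=\tau^{10}$, $r^{-3/2}\lesssim\theta\varepsilon$ and $\theta T^{1/4}=\tau^{1/4}$.

Throughout, $L$ is large. An event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(L^{-n})$ for every $n$, uniformly in the parameters. We write $X\prec Y$ if $|X|\le L^\kappa Y$ w.o.p. for every $\kappa>0$.

Outside Section 3 and Appendix B, $\kappa$ is a fixed small number. Then $X\lessapprox Y$, or $X=\mathcal O(Y)$, means $|X|\le C'L^{C\kappa}Y$, with $C$ absolute and $C'$ independent of $L$. We choose $\kappa$ so that all the finitely many factors $L^{C\kappa}$ below are at most $\tau^{-1/4000}$.

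Finally, $D_k$ is the derivative in the direction $dB\mapsto dB+k\,dt$, where always $\int\|k\|_2^2\,dt\le1$, and $|DX|=\sup_k|D_kX|$.

## 2 Solution theory

### 2.1 The flow over one mesoscopic time step

With $u=\nabla h$, the drift in (1.1) is $\nabla^-V(u)+\theta\mathsf SF(u)$. Put $a=V'(u)$, $b=F'(u)$, $a'=V''(u)$ and $b'=F''(u)$. The linearised operator is
$$\mathcal Lv=\partial_tv-\nabla^-(a\nabla v)-\theta\mathsf S(b\nabla v).$$
Since $a\pm\theta b\ge(2\Lambda)^{-1}$, it obeys the maximum principle. The flow of (1.1) is therefore a contraction in the supremum norm. If $v_1,v_2$ are first variations of $h$ with gradients $w_1,w_2$, the second variation solves
$$\mathcal Lv_{12}=\nabla^-(a'w_1w_2)+\theta\mathsf S(b'w_1w_2).\tag{2.1}$$

Let $\alpha=12/25$ and $d(x,y)=|x-y|/L$. Let $\mathcal Y_N$ be the set of functions $Y=\Phi(G)$ with $G\colon\mathbb Z_L\to[-N,N]$ and $|G(x)-G(y)|\le Nd(x,y)^\alpha$. We write
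$$(f,\varphi)=L^{-1}\sum_{\mathbb Z_L}f\varphi,\qquad e_j(x)=e^{-2\pi ijx/L},\qquad j_0=\tau^{-1/40}.$$

**Proposition 2.1.** *There are a number $c_*$ and an even probability measure $\mathsf Q$ on $\mathbb Z$, both depending on $L$, such that $\mathsf Q_j=\sum_y\mathsf Q(y)e_j(y)$ satisfies*
$$\mathsf Q_j=1-4\pi^2\nu j^2\tau+\mathcal O(j^2\tau^{9/8})\ \ (|j|\le j_0),\qquad 1\wedge\tau j^2\lessapprox1-\mathsf Q_j^2\ \ (|j|\le L/2),\tag{2.2}$$
*and the following holds for each $N$, uniformly over $Y\in\mathcal Y_N$.*

*There is a centred random function $\mathcal M$ on $\mathbb Z_L$, depending measurably on $Y$ and $B|_{[0,T]}$, such that the solution with $\Phi(\theta h(0))=Y$ satisfies w.o.p.*
$$\Phi(\theta h(T)-c_*)=\mathsf Q*Y+\mathcal M+\mathcal O(\tau^2),\qquad\sup_{t\le T}\big\|\theta h(t)-\theta h(0)-c_*\tfrac tT\big\|_\infty\lessapprox\tau^{1/5}.\tag{2.3}$$
*Moreover, for $2\le q<\infty$, deterministic $\varphi$ and $|j|\le j_0$,*
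$$\|\mathcal M(x)\|_{L^q}\lessapprox\tau^{1/4},\qquad\|\mathcal M(x)-\mathcal M(y)\|_{L^q}\lessapprox d(x,y)^{1/2},\tag{2.4}$$
$$\|(\mathcal M,\varphi)\|_{L^q}\lessapprox\tau^{1/2}(\varphi,\bar\varphi)^{1/2},\tag{2.5}$$
$$\big\|\big(\mathcal M-\theta(1+\beta Y)B(T),e_j\big)\big\|_{L^q}\lessapprox\tau^{1/2+1/16}.\tag{2.6}$$

The proof occupies Sections 3–5.

### 2.2 Proof of Theorem 1.3

Both flows are contractions in the supremum norm, so we may assume that $H_0$ is smooth and $\theta h(0)=H_0(\cdot/L)$. Set $C_L=c_*/\tau$ and $n_*=\lceil t_*/\tau\rceil$, and fix $N$ large. Define
$$Y_0=\Phi(\theta h(0)),\qquad Y_{n+1}=\mathsf Q*Y_n+\mathcal M_n,\qquad\mathfrak n=\min\{n:Y_n\notin\mathcal Y_N\}.$$
For $n<\mathfrak n$, the function $\mathcal M_n$ is built from $Y_n$ and the increments of $B$ on $[nT,(n+1)T]$. For $n\ge\mathfrak n$ it is zero. The $\mathcal M_n$ are martingale differences, and
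$$Y_n=\mathsf Q^{*n}*Y_0+\sum_{i<n}\mathsf Q^{*(n-1-i)}*\mathcal M_i.$$

*Step 1. Regularity.* By (2.2) there is $n_0\lessapprox1$ such that
$$\tau\sum_{l=n_0}^{n_*}\mathsf Q_j^{2l}\lessapprox(1+j^2)^{-1}\qquad(|j|\le L/2).$$
We bound the terms with $n-1-i<n_0$ individually by (2.4) and (2.5). For the others we use (2.5), Plancherel's identity and Burkholder's inequality $\|\sum X_i\|_{L^q}^2\lesssim\sum\|X_i\|_{L^q}^2$. Since $\sum_j(1+j^2)^{-1}(1\wedge j^2d^2)\lesssim d$, this gives
$$\|Y_n(x)-Y_n(y)\|_{L^q}\lessapprox d(x,y)^{1/2}\qquad(n\le n_*).\tag{2.7}$$
In the same way, the modes $|j|>j_0$ contribute $\mathcal O(j_0^{-1/2})=\mathcal O(\tau^{1/80})$ to $Y_n(x)$ in $L^q$.

*Step 2. Identification.* In the modes $|j|\le j_0$ we replace $\mathcal M_i$ using (2.6), at a total cost $\mathcal O(j_0\tau^{1/16})$. We then replace $\mathsf Q_j^{n-1-i}$ by $e^{-4\pi^2\nu j^2(n\tau-s)}$ for $s\in[i\tau,(i+1)\tau]$, at a cost $\mathcal O(j_0^3\tau^{1/8})$.

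Let $\mathsf p_t$ be the kernel of $e^{\nu t\partial_x^2}$ restricted to these modes. Up to $\mathcal O(\tau^{1/80})$ in $L^q$, the variable $Y_n(x)$ equals
$$\big(e^{\nu n\tau\partial_x^2}Z(0)\big)(\tfrac xL)+\sum_{i<n\wedge\mathfrak n}\int_{i\tau}^{(i+1)\tau}\!\!\int_{\mathbb T}\mathsf p_{n\tau-s}(\tfrac xL-y)\big(1+\beta Y_i(\lfloor Ly\rfloor)\big)\,\xi(ds,dy).$$
In $L^q$, the field $Z$ is Hölder continuous with exponents $1/4$ in time and $1/2$ in space [Wal86]. Hence $Z_n=Z(n\tau,\cdot/L)$ satisfies the same relation, without the stopping.

Set $\delta_n=\max_x\|\mathbf 1_{n\le\mathfrak n}(Y_n-Z_n)(x)\|_{L^q}$. The Burkholder–Davis–Gundy inequality gives
$$\delta_n^2\le\mathcal O(\tau^{1/40})+C_q\sum_{i<n}\Big(\frac{\tau}{n-i}\Big)^{1/2}\delta_i^2,$$
and Gronwall's lemma yields $\delta_n\lessapprox\tau^{1/80}$.

Interpolating with (2.7), the increments of $\mathbf 1_{n\le\mathfrak n}(Y_n-Z_n)$ are $\mathcal O(\tau^{1/2000}d^\alpha)$ in every $L^q$. A union bound over $n,x,y$ shows that $Y_n-Z_n\to0$ in the discrete $C^\alpha$ norm, in probability and uniformly over $n\le n_*\wedge\mathfrak n$. Since $\sup_{t\le t_*+1}\|H(t)\|_{C^\alpha}<\infty$ almost surely,
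$$\lim_{N\to\infty}\limsup_{L\to\infty}\mathbb P(\mathfrak n\le n_*)=0.$$

*Step 3. Conclusion.* By contraction and the first part of (2.3), the quantity $\|\theta h(nT)-nc_*-\Phi^{-1}(Y_n)\|_\infty$ increases w.o.p. by at most $\mathcal O(\tau^2)$ in each step before $\mathfrak n$. It therefore remains $\mathcal O(\tau)$ up to $n_*\wedge\mathfrak n$. The second part of (2.3) covers the intermediate times. ∎

## 3 Stochastic estimates for the frozen dynamics

Set $\hat u=\hat u^0$, $m=\partial_p\hat u^p|_{p=0}$ and $m_2=\partial_p^2\hat u^p|_{p=0}$. Let $\hat a,\hat b,\hat a',\hat b'$ be the coefficients evaluated at $\hat u$. Then
$$\partial_tm=\Delta(\hat am),\qquad\partial_tm_2=\Delta(\hat am_2+\hat a'm^2).$$
This section proves Proposition 1.2 together with the following bounds.

**Proposition 3.1.** *There is a random variable $1\le K\prec1$ such that the following hold on $[0,L^2]$.*

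*(a) If $v$ is periodic, $\partial_tv=\nabla^-(\hat a\nabla v+f_1)+f_0$ on $[s,t]$, and $v(s)=v'+v''$ with periodic summands, then*
$$\|\nabla v(t)\|_\infty\le K\Big(\|\nabla v'\|_\infty+\frac{\|v''\|_\infty}{\sqrt{t-s}}+\|f_1\|_\infty+\sqrt{t-s}\,\|f_0\|_\infty\Big).\tag{3.1}$$

*(b) One has $K^{-1}\le m\le K$ and $|\hat u|+|m_2|+r^{1/2}|\mathsf A\hat u|\le K$.*

*(c) For $t\ge\rho^2$ and $|I|\le3r$, the sum over $I$ of each of*
$$m-1,\qquad\hat am-\nu,\qquad m_2,\qquad\hat am_2+\hat a'm^2,\qquad\hat bm_2+\hat b'm^2-\lambda$$
*is at most $Kr^{1/2}$ in absolute value.*

We begin with a fixed slope.

**Lemma 3.2.** *Uniformly over $|p|\le1$, the bound (3.1) holds for the coefficient $V'(\hat u^p)$ with a constant $K_p\prec1$. Moreover, for Lipschitz $f$,*
$$\sup_{t\le L^2}\max_{|I|\le L^{1/2}}|I|^{-1/2}\Big|\sum_I\big(f(\hat u^p)-\mathbb Ef(\hat u^p)\big)\Big|\prec1.\tag{3.2}$$

*Proof.* Fix $R\in[L^\kappa,L^{1/2}]$ and use the notation of Appendix B. Suppose that (B.1) holds up to time $t$. We claim that for $p'\in\{p,p+\eta\}$ and $|I|\le3R$,
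$$\sum_I|D_k\hat u^{p'}(t)|\lesssim R^{1/2}\log L.\tag{3.3}$$

The function $v=D_k\hat h^{p'}$ solves $\partial_tv=\nabla^-(a\nabla v)+\sigma*k$ with $a=V'(\hat u^{p'})$. Let $w=\nabla v$ and $\varpi(y)=1/\cosh((y-x)/R)$ for some $x\in I$. While $k$ vanishes we have $\partial_t|w|\le\Delta(a|w|)$. Hence $\sum\varpi|w|$ then grows by at most a constant factor over a time $R^2$. We split $k$ according to the lag $t-s$.

- For lags above $R^2$, subtract the solution $v_0$ of $\partial_tv_0=\Delta v_0+\sigma*k$, which has $\sup_s\|\nabla v_0(s)\|_2\lesssim1$. Lemma B.1 gives $|||w|||_\infty\lesssim R^{-1/2}\log L$. So $\sum\varpi|w(s)|\lesssim R^{1/2}\log L$ for some $s\in[t-R^2,t]$.
- For lags in $[4^i,4^{i+1}]\cap[1,R^2]$, the energy estimate gives $\int\|w\|_2^2\lesssim4^i$. So $\|w(s)\|_2\lesssim1$ for some $s\in[t-4^i,t]$.
- For lags below $1$, we have $\|w(t)\|_2\lesssim1$ directly.

Summing these contributions proves (3.3).

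Thus the variables in (B.1), divided by $\eta^2$, have derivatives $\lesssim R^{-1/6}\log L$ for as long as (B.1) holds. By Lemma A.1, (B.1) holds w.o.p. on $[0,L^2]$. Now (3.3) and (A.1), with $R=|I|\vee L^\kappa$, give (3.2).

For (3.1), take $R=L^\kappa$ and first let $v(s)=0$ and $f_0=0$. Since $|\partial_tw|\lesssim\|w\|_\infty+\|f_1\|_\infty$, Lemma B.1 yields
$$\|w\|_\infty\lesssim R^{3/2}|||w|||_\infty+\|f_1\|_\infty\lesssim L^{2\kappa}\|f_1\|_\infty.$$
The remaining terms reduce to this case. We remove $v'$ by subtracting it, and $f_0$ by subtracting the solution of the heat equation with source $f_0$. The homogeneous solution with data $v''$ is bounded by $\|v''\|_\infty$. Multiplying it by a linear cut-off in time turns it into a solution with zero data and $|f_0|\le\|v''\|_\infty/(t-s)$. ∎

*Proof of Propositions 1.2 and 3.1.* Part (a) is contained in Lemma 3.2.

*Step 1. Derivatives in the slope.* The function $w_j=\partial_p^j\hat u^p$ has constant initial data and solves $\partial_tw_j=\Delta(V'(\hat u^p)w_j+f_j)$. Here $f_j$ is a polynomial in $w_1,\dots,w_{j-1}$ with bounded coefficients. By induction, Lemma 3.2 gives $\|w_j\|_\infty\prec1$. Contraction in $\ell^1$ also gives the deterministic bound $\|w_j\|_\infty\le L^{C_j}$, so exceptional events do not affect moments.

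For smooth $G$ on $[-1,1]$, $j<n$ and $\delta\le1$,
$$\sup|G^{(j)}|\lesssim_n\delta^{-j-1}\int|G|\,dp+\delta^{n-j-1}\int|G^{(n)}|\,dp.\tag{3.4}$$
We take $\delta=L^{-\kappa}$ and $n$ large, and use Minkowski's inequality. This shows that (3.2) remains true after differentiation in $p$, for $f\in\{\mathrm{id},V,F\}$.

*Step 2. The means.* Write $f_L(p,t)=\mathbb Ef(\hat u^p(t,0))$ and let $\rho^2\le t\le L^2$. Let $G$ be the difference between $\hat h^p$ and the solution restarted from $px$ at time $t-\rho^2$. It solves a uniformly parabolic equation in divergence form. The energy estimate with weight $\varpi(y)=1/\cosh(y/\rho)$ and (3.2) give
$$\mathbb E\int_{t-\rho^2}^t\sum\varpi|\nabla G|^2\lesssim\mathbb E\sum_y\varpi(y)\,|G(t-\rho^2,y)-G(t-\rho^2,0)|^2\lesssim L^\kappa\rho^2.$$
The law of $\nabla G$ is translation invariant, and $\mathbb E|\nabla G|$ is non-increasing in time. Hence $|f_L(p,t)-f_L(p,\rho^2)|\lesssim L^{\kappa-9/40}$.

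For $L\le L'\le2L$, drive both systems with the same Brownian motions on $|x|\le L/3$. Iterating the Lipschitz bound on the drift $n=\lfloor L/4\rfloor$ times gives $|f_L(p,s)-f_{L'}(p,s)|\le L^C(Cs)^n/n!$. This is negligible for $s\le2\rho^2$.

By (3.4), these comparisons extend to all derivatives in $p$, up to an arbitrarily small power of $L$. Summing over dyadic values of $L$ shows that $\bar f$ exists and is smooth, with
$$\|f_L(\cdot,t)-\bar f\|_{C^2}\lesssim L^{-1/5}\qquad(\rho^2\le t\le L^2).$$
Reflection shows that $\bar V$ is odd, so $\bar V''(0)=0$. Since $w_1\ge0$ has mean one, $\Lambda^{-1}\le\bar V'\le\Lambda$. This proves Proposition 1.2, part (c), and the upper bounds in (b).

*Step 3. The lower bound.* We use a doubling argument of the type in [FS84]. Extend $m$ and $\hat a$ by $1$ to negative times. Let $\zeta(y)=\max(1-y^2,0)^4$ and
$$\varphi(s,y)=e^{-Cs/\ell^2}\zeta\Big(\frac{y-x}{3\ell-2s/\ell}\Big),\qquad0\le s\le\ell^2.$$
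Near $\pm1$, the function $\zeta''$ is convex and dominates any fixed multiple of $|\zeta'|$. On the rest of its support, $\zeta$ is bounded below. So for large constants $C,\ell_0$, we have $\partial_s\varphi+a\Delta\varphi\ge0$ for all $a\in[\Lambda^{-1},\Lambda]$ and $\ell\ge\ell_0$.

Testing the equation for $m$ gives
$$\sum_{|y-x|\le\ell}m(t,y)\ge c\sum_{|y-x|\le2\ell}m(t-\ell^2,y).$$
Also $m(t,x)\gtrsim\sum_{|y-x|\le\ell_0}m(t-1,y)$. We iterate until $\ell\ge L^\kappa$, where by Step 1 all such sums exceed $1$ w.o.p. Thus $m\gtrsim L^{-C\kappa}$ for every $\kappa>0$. ∎

## 4 Stochastic estimates for the linearised equation

Let $\mathcal G$ be the set of periodic $g$ with
$$\|\nabla g\|_\infty\le\theta\tau^{-3},\qquad|g(x)-g(y)|\le\tau^{-1/8}|x-y|^{1/2}.$$
Let $h^g$ solve (1.1) with initial condition $g$. For such a solution, define $\psi$ by $\mathcal L\psi=0$ and $\psi(0,x)=x$, and set $M=\nabla\psi$. The function $M$ is positive and periodic, with spatial mean one.

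**Proposition 4.1.** *W.o.p. the following hold on $[0,T]$, simultaneously for all $h=h^g$ with $g\in\mathcal G$:*
$$|u-\hat u|\lessapprox\varepsilon,\qquad M+M^{-1}\lessapprox1,\tag{4.1}$$
$$|w-m\,\mathsf A^2w|\lessapprox\varepsilon\|w\|_\infty\quad\text{for }t\ge2\rho^2,\text{ if }\mathcal Lv=0\text{ and }w=\nabla v\text{ is periodic},\tag{4.2}$$
$$|M-m|\lessapprox\tau^{1/8},\qquad|\psi-x|\lessapprox\tau^{1/8}\sqrt T,\tag{4.3}$$
$$|h(T,x)-h(T,y)|\lessapprox\tau^{-1/8}|x-y|^{1/2}\quad\text{for }|x-y|\le\sqrt T.\tag{4.4}$$
*Moreover, $\theta|h^0-\mathbb Eh^0|\lessapprox\tau^{1/4}$.*

We work on the event $K\le L^\kappa$. Call a function *oscillating* if, at times $t\ge\rho^2$, its sums over intervals with $|I|\le3r$ are $\mathcal O(r^{1/2})$. Call $\varphi$ *slowly varying* if
$$|\varphi|+r|\nabla\varphi|+r^2(|\Delta\varphi|+|\partial_t\varphi|)\lesssim1.$$
If $n$ and $J$ are oscillating, $\partial_tn=\Delta J$, and $\varphi$ is slowly varying, then
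$$\nabla(\varphi\,\mathsf In)=\varphi n+\mathcal O(r^{-1/2}),\qquad\partial_t(\varphi\,\mathsf In)=\nabla^-\big(\varphi J+\mathcal O(r^{-1/2})\big)+\mathcal O(r^{-3/2}).\tag{4.5}$$
This follows from (1.3) and the identity $\varphi\Delta\Sigma=\nabla^-(\varphi\nabla\Sigma-\Sigma\nabla\varphi)+\Sigma\Delta\varphi$ with $\Sigma=\mathsf IJ$. The estimate is pathwise, so $\varphi$ may be arbitrarily correlated with the noise.

**Lemma 4.2.** *Let $K\le L^\kappa$, $g\in\mathcal G$ and $t_0\le T$. If*
$$|\mathsf Au|\le\varepsilon,\qquad|\mathsf AM-1|\le\tfrac12\tag{4.6}$$
*on $[0,t_0]$, then (4.1) and (4.2) hold on $[0,t_0]$. Moreover $|M-m|\lessapprox\varepsilon+\|\mathsf AM-1\|_\infty$ there.*

*Proof.* The difference $G=h-\hat h^0$ solves the equation in Proposition 3.1(a), with $|f_1|\lesssim|\nabla G|^2$ and $f_0=\theta\mathsf SF(u)$. For $t\ge\rho^2$, apply (3.1) on $[t-\rho^2,t]$ with $v'=\mathsf AG(t-\rho^2)$. For $t\le\rho^2$, apply it on $[0,t]$ with $v'=g$. The quantity $y(t)=\sup_{s\le t}\|\nabla G(s)\|_\infty$ then satisfies
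$$y\lessapprox\varepsilon+\varepsilon y+y^2.$$
By continuity, $y\lessapprox\varepsilon$.

For (4.2), normalise $\|w\|_\infty=1$. Let $\bar v$ solve $\partial_t\bar v=\nu\Delta\bar v$ from $\mathsf A^2v(t-\rho^2)$ at time $t-\rho^2$. Then $\varphi=\nabla\bar v$ is slowly varying. By (4.5), the periodic function
$$v-\bar v-\varphi\,\mathsf I(m-1)$$
solves the equation in Proposition 3.1(a) with $f_1=\mathcal O(\varepsilon)$, $f_0=\mathcal O(\theta)$ and initial value $\mathcal O(r)$. Hence $w=\varphi m+\mathcal O(\varepsilon)$ at time $t$. At that time $|\nabla\varphi|\lesssim1/\rho$, so averaging gives $\mathsf A^2w=\varphi+\mathcal O(\varepsilon)$. This proves (4.2).

For $t\le2\rho^2$, applying (3.1) to $\psi-\partial_p\hat h^p|_{p=0}$ gives $|M-m|\lessapprox\varepsilon\|M\|_\infty$. For later times we use (4.2) with $v=\psi$. Since $\frac12\le\mathsf A^2M\le\frac32$, Proposition 3.1(b) yields first $M\lessapprox1$ and then the remaining claims. ∎

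*Proof of Proposition 4.1. Step 1. Flat data.* Let $g=0$. The variables $u$ and $M-1$ are centred by translation invariance, and $\psi-x$ is centred by reflection symmetry.

While (4.6) holds, Lemma 4.2 makes Lemma C.1 available. Part (d) of that lemma gives $\|D_ku(t)\|_2\lessapprox1$. By (2.1), $D_k\psi$ solves the equation in part (e), with $\|f\|_*\lessapprox1$. Together with part (c), we obtain
$$\Big|D\sum_Iu\Big|\lessapprox|I|^{1/2},\qquad|D\mathsf AM|\lessapprox\tau^{1/4},\qquad|D\psi|\lessapprox\tau^{1/4}\sqrt T,\qquad\theta|Dh|\lessapprox\tau^{1/4}\tag{4.7}$$
for $|I|\le L$. Lemma A.1, applied to $\varepsilon^{-1}\mathsf Au$ and $2(\mathsf AM-1)$, shows that (4.6) holds w.o.p. on $[0,T]$. By (A.1), the four variables in (4.7), once centred, obey w.o.p. the same bounds as their derivatives.

*Step 2. General data.* The rest is deterministic. Consider $h^{\gamma g}$ for $\gamma\in[0,1]$, and suppose that it satisfies (4.6) on $[0,T]$. We use Lemma C.1(b), once directly and once after writing $g=\mathsf A_\ell g+(g-\mathsf A_\ell g)$ with $\ell=\lceil\sqrt{1+t}\,\rceil$. This gives
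$$\|\partial_\gamma u(t)\|_\infty\lessapprox\theta\tau^{-3}\wedge\tau^{-1/8}(1+t)^{-1/4}.$$
By (2.1) and Lemma C.1(e), it follows that $|\partial_\gamma\mathsf AM|\lessapprox\tau^{1/8}$ and $|\partial_\gamma\psi|\lessapprox\tau^{1/8}\sqrt T$.

Integrating from $\gamma=0$ strictly improves (4.6), which therefore holds up to $\gamma=1$ by continuity. The integrated bounds and Lemma 4.2 give (4.1)–(4.4). ∎

## 5 Proof of Proposition 2.1: Asymptotic linearity

The next three lemmas hold on the event of Proposition 4.1. We use the kernel $P$, the walk $X$ and the functions $\Gamma_1,\Gamma_2$ of Appendix C. By (4.3) and Lemma C.1(a), a walk started from $x$ at a time $t\le T$ satisfies, for each $s\le t$,
$$|X_s-x|\lessapprox\sqrt T\quad\text{except with probability }\lesssim e^{-L^\kappa}.\tag{5.1}$$
Define the seminorm
$$[f]=\sup_{2\rho^2\le t\le T}\max_x\frac1T\Big|\int_{2\rho^2}^t\sum_yP(t,x;s,y)f(s,y)\,ds\Big|.$$

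**Lemma 5.1.** *One has $[\nabla f]+[\partial_tf]\lessapprox\theta\|f\|_\infty$. If $\varphi$ is slowly varying and $f$ is either $\hat bm_2+\hat b'm^2-\lambda$ or $\hat am^2-\nu$, then $[\mathsf S(\varphi f)]\lessapprox\varepsilon$.*

*Proof.* The bound on $[\nabla f]$ is Lemma C.1(e). For $[\partial_tf]$, write
$$\partial_tf=\mathcal Lf+\nabla^-(a\nabla f)+\theta\mathsf S(b\nabla f)$$
and use $[\mathcal Lf]\le2\|f\|_\infty/T$. The product rule then gives
$$[\varphi\nabla G]\lessapprox r^{-1}\|G\|_\infty,\qquad[\varphi\,\partial_tG]\lessapprox\theta\|G\|_\infty.$$

Since $\mathsf S=2-\nabla^-$, it suffices to bound $[\varphi f]$. The first choice of $f$ is oscillating, so $f=\nabla\mathcal O(r^{1/2})+\mathcal O(r^{-1/2})$, and the claim follows.

For the second, set $\phi=\mathsf I(m-1)$ and $\Sigma=\mathsf I(\hat am-\nu)$. Both are $\mathcal O(r^{1/2})$, with gradients $\mathcal O(1)$, and $\partial_t\phi=\Delta\Sigma$. Multiplying $m=1+\nabla\phi+\mathcal O(r^{-1/2})$ by $\hat am=\nu+\nabla\Sigma+\mathcal O(r^{-1/2})$ gives
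$$\hat am^2-\nu=\nabla(\Sigma+\nu\phi)+\nabla^-(\phi_+\nabla\Sigma)-\tfrac12\partial_t\phi^2+\mathcal O(r^{-1/2}).$$
Hence $[\varphi f]\lessapprox r^{-1/2}+\theta r\lesssim\varepsilon$. ∎

**Lemma 5.2** (superposition). *Let $g\in\mathcal G$ with $\|\theta g\|_\infty\le N$, and let $P^0$ be the kernel associated with $h^0$. Then for $t\le T$,*
$$\Phi\big(\theta h^g(t,x)-\theta h^0(t,x)\big)=\sum_yP^0(t,x;0,y)\,\Phi(\theta g(y))+\mathcal O(\tau^5).$$

*Proof.* Define $g_\gamma$ by $\Phi(\theta g_\gamma)=\gamma\Phi(\theta g)$ for $\gamma\in[0,1]$. The map $y\mapsto\Phi^{-1}(\gamma\Phi(y))$ is $1$-Lipschitz and fixes $0$. So $g_\gamma\in\mathcal G$, and $h=h^{g_\gamma}$ satisfies $\theta|h-h^0|\le N$. With $v=\partial_\gamma h$,
$$\partial_\gamma^2\,\Phi(\theta h-\theta h^0)=\theta e^{\beta\theta(h-h^0)}\,\Theta,\qquad\Theta=\partial_\gamma^2h+\theta\beta v^2.$$
By Taylor's formula, it suffices to show that $\theta|\Theta|\lessapprox\tau^5$.

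By construction $\Theta(0)=0$. Let $w=\nabla v$. From (2.1) and the identity $\mathcal L(v^2)=-\mathsf S(aw^2)-\theta\nabla^-(bw^2)$,
$$\mathcal L\Theta=\nabla^-\big((a'-\theta^2\beta b)w^2\big)+\theta\mathsf S\big((b'-\beta a)w^2\big).$$
Lemma C.1(b) gives $\omega:=\|w\|_\infty\lessapprox\theta\tau^{-3}$. We may assume $\omega>0$, since otherwise $\Theta=0$. The function $\varphi=(\mathsf A^2w/\omega)^2$ is slowly varying, because $\partial_tw=\Delta(aw)+\theta\nabla\mathsf S(bw)$ and $\theta r\le1$.

For $t\ge2\rho^2$, (4.1) and (4.2) give
$$\omega^{-2}\mathcal L\Theta=\nabla^-\big(\varphi\hat a'm^2+\mathcal O(\varepsilon)\big)+\theta\mathsf S\big(\varphi(\hat b'-\beta\hat a)m^2\big)+\mathcal O(\theta\varepsilon).$$
The first term is removed by the random counterterm $\varphi\,\mathsf Im_2$. Indeed, by (4.5),
$$\mathcal L(\varphi\,\mathsf Im_2)=\nabla^-\big(\varphi\hat a'm^2+\mathcal O(\varepsilon)\big)-\theta\mathsf S(\varphi\hat bm_2)+\mathcal O(\theta\varepsilon).$$
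Since $\lambda=\beta\nu$, the difference $\tilde\Theta=\omega^{-2}\Theta-\varphi\,\mathsf Im_2$ satisfies
$$\mathcal L\tilde\Theta=\theta\,\mathsf S\Big(\varphi\big(\hat bm_2+\hat b'm^2-\lambda\big)-\beta\varphi\big(\hat am^2-\nu\big)\Big)+\nabla^-\mathcal O(\varepsilon)+\mathcal O(\theta\varepsilon).$$

By Lemma 5.1, $[\mathcal L\tilde\Theta]\lessapprox\theta\varepsilon$. For $t\le2\rho^2$ the maximum principle gives $|\Theta|\lesssim\omega^2\rho^2$. Altogether,
$$\theta|\Theta|\lessapprox\theta\omega^2\big(\theta\varepsilon T+\rho^2+r^{1/2}\big)\lessapprox\varepsilon\tau^{-5}=\tau^5.\qquad∎$$

**Lemma 5.3.** *For $g\in\mathcal G$, set $\Pi(s,y)=\sum_{x\in\mathbb Z}P(T,x;s,y)$. Then*
$$\sum_yP(T,x;0,y)(y-x)^2=2\nu T+\mathcal O(\tau^{1/8}T),\qquad\frac1{LT}\int_0^T\|\Pi-1\|_2^2\,ds\lessapprox\tau^{1/8}.$$

*Proof.* By (4.1) and (4.3), $\Gamma_i=\mathsf S(\hat am^i)+\mathcal O(\tau^{1/8})$. Lemma 5.1 with $\varphi=1$ therefore gives
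$$\int_0^T\sum_yP(T,x;s,y)\Gamma_2(s,y)\,ds=2\nu T+\mathcal O(\tau^{1/8}T).\tag{5.2}$$
The left-hand side is the variance of $X_0$, whose mean is $\psi(T,x)$. With (4.3), this proves the first claim.

For the second, start independent walks $X,X'$ at time $T$ from uniform points of $\mathbb Z_L$. At time $s$, each has law $\Pi(s)/L$ modulo $L$. Let $\mathsf d_s=\psi(s,X_s)-\psi(s,X_s')$, and let $G$ be $L$-periodic with $G(z)=z(L-z)$ on $[0,L]$. The walks cannot cross without meeting, so Dynkin's formula gives, for the expectation $\mathbf E$ over the walks,
$$\mathbf EG(\mathsf d_0)-\mathbf EG(\mathsf d_T)=\frac2L\int_0^T\sum_{\mathbb Z_L}\big(\Pi^2\Gamma_1-\Pi\,\Gamma_2\big)\,ds.\tag{5.3}$$

For a probability measure $\mu$ on $\mathbb R/L\mathbb Z$, Fourier expansion shows that
$$\iint G(z-z')\,d\mu\,d\mu=\frac{L^2}6-2L\min_c\int_0^L\Big(\mu[0,z]-\frac zL-c\Big)^2dz.$$
The left-hand side of (5.3) is therefore at most $C(1+\|\psi-x\|_\infty)^2\lessapprox\tau^{1/4}T$. With (5.2) we get
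$$\frac1{LT}\int_0^T\sum\Pi^2\Gamma_1\le2\nu+\mathcal O(\tau^{1/8}).$$

Set $U=(LT)^{-1}\int_0^T\|\Pi\|_2^2\ge1$. The energy inequality (C.1) gives
$$\sup_s\|\Pi\|_2^2+\int_0^T\|\nabla\Pi\|_2^2\lesssim\theta^2LTU.$$
For $s\ge\rho^2$ we have $\Gamma_1=2\nu+\nabla\mathcal O(r^{1/2})+\mathcal O(\tau^{1/8})$. Summing by parts,
$$\frac1{LT}\int_0^T\sum\Pi^2\Gamma_1\ge\big(2\nu-\mathcal O(\tau^{1/8}+\theta r^{1/2}+\theta^2\rho^2)\big)U.$$
Thus $U-1\lessapprox\tau^{1/8}$. This is the second claim, since $\Pi$ has spatial mean one. ∎

*Proof of Proposition 2.1. Step 1. The kernel.* Let $c(t)=\theta\,\mathbb Eh^0(t,0)$ and $\Omega_0=\{|\theta h^0(T,0)-c(T)|\le1\}$. Define $c_*$ and $\mathsf Q$ by
$$\mathbb E\big[\Phi(\theta h^0(T,0)-c_*)\mid\Omega_0\big]=0,\qquad\mathsf Q(y)=\mathbb E\big[e^{\beta(\theta h^0(T,0)-c_*)}P^0(T,0;0,y)\mid\Omega_0\big].$$
Then $\mathsf Q$ is a probability measure, and it is even by reflection symmetry. By Proposition 4.1, $c_*=c(T)+\mathcal O(\tau^{1/4})$, and the exponential weight is $1+\mathcal O(\tau^{1/4})$ w.o.p.

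Exceptional events do not affect moments, since the jump rates are bounded. So by Lemma 5.3 and (5.1), $\mathsf Q$ has variance $2\nu T+\mathcal O(\tau^{1/8}T)$ and fourth moment $\mathcal O(T^2)$. This gives the first part of (2.2).

Next, $\mathsf Q$ is within $\mathcal O(\tau^{1/4})$ in $\ell^1$ of $\mathbb EP^0(T,0;0,\cdot)$. By translation invariance and Lemma C.1(b), the gradient of the latter has $\ell^1$ norm $\mathcal O(T^{-1/2})$. Hence $|\mathsf Q_j|\le\frac12$ for $j_1\le|j|\le L/2$, with some $j_1\lessapprox\tau^{-1/2}$. For $0<|j|<j_1$, use the general inequality $1-\mathsf Q_{nj}^2\le n^2(1-\mathsf Q_j^2)$ with $n=\lceil j_1/|j|\rceil$. This completes (2.2).

*Step 2. The expansion.* For $Y=\Phi(G)\in\mathcal Y_N$, set $g=\theta^{-1}\mathsf A_{\lfloor\tau^5L\rfloor}G$. Then
$$\|\theta g-G\|_\infty\lesssim\tau^{12/5},\qquad|\nabla g|\lesssim\theta\tau^{-13/5},\qquad|g(x)-g(y)|\lesssim\tau^{-1/10}|x-y|^{1/2}.$$
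So $g\in\mathcal G$, and by contraction it suffices to prove (2.3) for $h^g$.

Let $\chi$ be smooth and compactly supported, with $\chi=\Phi$ on $[-N-1,N+1]$. Define
$$\tilde Z=\chi(\theta h^g(T)-c_*),\qquad\mathcal M=\tilde Z-\mathbb E\tilde Z.$$
The cut-off is inactive w.o.p. Since $\Phi(y+y')=\Phi(y)+e^{\beta y}\Phi(y')$, Lemma 5.2 gives $\mathbb E\tilde Z=\mathsf Q*Y+\mathcal O(\tau^{12/5})$. This is the first part of (2.3).

Lemma 5.2, (5.1) and Proposition 4.1 also show that w.o.p.
$$\theta h^g(t)=G+c(t)+\mathcal O(\tau^{1/5})\qquad(t\le T).\tag{5.4}$$
By the Markov property and contraction, for $s+t\le T$,
$$|c(s+t)-c(s)-c(t)|\le\sup_{s\le T}\mathbb E\|\theta h^0(s)-c(s)\|_\infty=:\delta\lessapprox\tau^{1/4}.$$
The function $\tilde c(t)=c(t)-c(T)t/T$ satisfies the same inequality and vanishes at $T$. Hence $|\tilde c(t)|\ge\|\tilde c\|_\infty-\delta$ for some $t\le T/2$. Evaluating at $2t$ gives $\|\tilde c\|_\infty\le3\delta$. This completes (2.3).

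*Step 3. The fluctuations.* We apply (A.1), using $D_k\tilde Z=\theta\chi'(\theta h^g(T)-c_*)\,v$ with $v=D_kh^g(T)$. W.o.p.,
$$\theta\|v\|_\infty\lessapprox\tau^{1/4},\qquad\|\nabla v\|_2\lessapprox1,\qquad\|v\|_2\lessapprox\sqrt T.$$
The first two bounds are Lemma C.1(c) and (d). For the third, (5.1) and Lemma C.1(c) bound $v(x)^2$ by $\mathcal O(\sqrt T)$ times the squared norm of $k$ within distance $\mathcal O(\sqrt T)$ of $x$, up to a negligible error. We then sum over $x$. These three bounds and (4.4) give (2.4) and (2.5).

For (2.6), put $f=(1+\beta Y)e_j$. W.o.p.,
$$D_k(\mathcal M,e_j)=\frac\theta L\int_0^T\sum_{y\in\mathbb Z_L}(\sigma*k)(s,y)\sum_{x\in\mathbb Z}\big(1+\beta\tilde Z(x)\big)e_j(x)P(T,x;s,y)\,ds.$$
By (5.1) and (5.4), the inner sum equals $\Pi(s,y)\big(f(y)+\mathcal O(\tau^{1/5})\big)$, up to a negligible error. Convolution with $\sigma(-\cdot)$ changes $f$ by $\mathcal O(\tau^{1/5})$. By Lemma 5.3, the variable in (2.6) thus has derivative
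$$\lessapprox\theta L^{-1}\sqrt{LT}\,\tau^{1/16}=\tau^{1/2+1/16}.\qquad∎$$

## Appendix A. Gaussian integration by parts

We use integration by parts through its standard consequence, the Gaussian Poincaré inequality (see [Pis86]). If $X$ is Lipschitz along Cameron–Martin directions and $2\le q<\infty$, then
$$\|X-\mathbb EX\|_{L^q}\le C_q\big\||DX|\big\|_{L^q}.\tag{A.1}$$

On $[0,L^2]$, the maximum principle and $0\le M\le L$ give $|Dh|\lesssim L$ and $|D\psi|\lesssim L^4$ surely. The centred variables above therefore have moments, and Hölder norms in time, bounded by fixed powers of $L$. This has two consequences which we use freely. A bound on $|DX|$ that holds only w.o.p. may be inserted into (A.1). By a union bound over a fine grid, the resulting estimate holds w.o.p. at all points simultaneously, with the loss of an arbitrarily small power of $L$.

**Lemma A.1.** *Let $X_i(t)$, for $i\le L^C$ and $t\le t_1\le L^2$, be centred continuous processes with*
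$$X_i(0)=0,\qquad|DX_i(t)|\le L^C,\qquad\|X_i(t)-X_i(s)\|_{L^q}\le C_qL^C|t-s|^{1/2}.$$
*Suppose that for some $c>0$, w.o.p. and for all $t$,*
$$\max_{i,\,s\le t}|X_i(s)|\le1\quad\Longrightarrow\quad\max_i|DX_i(t)|\le L^{-c}.$$
*Then $\max_{i,t}|X_i(t)|\le L^{-c/2}$ w.o.p.*

*Proof.* Let $\Xi(t)=1\wedge\max_{i,s\le t}|X_i(s)|$. Almost surely,
$$|D\Xi(t)|\le\mathbf 1_{\Xi(t)<1}\sup_{i,\,s\le t}|DX_i(s)|.$$
Hence $\|\Xi(t)-\mathbb E\Xi(t)\|_{L^q}\lesssim_qL^{-c}$.

Suppose that $\mathbb E\Xi(t)\le\frac12$. Then $\Xi(t)<1$ w.o.p., and (A.1) gives $\|X_i(s)\|_{L^q}\lesssim_qL^{-c}$ for $s\le t$. Therefore $\Xi(t)\le L^{-c/2}$ w.o.p., and in particular $\mathbb E\Xi(t)\le\frac14$. Since $\mathbb E\Xi$ is continuous and starts at $0$, the supposition holds for all $t\le t_1$. ∎

## Appendix B. A criterion for gradient bounds

Let $L^\kappa\le R\le L^{1/2}$, $\eta=R^{-1/9}$ and $\ell=\lfloor\eta R\rfloor$. Tile $[0,\infty)\times\mathbb Z_L$ by boxes $Q$ of duration $R^2$ and width comparable to $R$. Let $|f|_Q$ be the root mean square of $f$ on $Q$, and set
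$$|||f|||_1=\sum_Q|f|_Q,\qquad|||f|||_\infty=\max_Q|f|_Q.$$
Functions are extended by zero after the time $t_0\le L^2$ below.

**Lemma B.1.** *Suppose that on $[0,t_0]$,*
$$\big|\mathsf A_\ell G(\hat u^{p'})-\mathbb EG(\hat u^{p'})\big|\le\eta^2\qquad\text{for }G\in\{\mathrm{id},V\},\ p'\in\{p,p+\eta\}.\tag{B.1}$$
*Let $a=V'(\hat u^{p'})$ for either value of $p'$. Then periodic solutions of $\partial_tv=\nabla^-(a\nabla v+f)$ with $v(0)=0$ satisfy*
$$|||\nabla v|||_\infty\lesssim\log L\;|||f|||_\infty.$$

*Proof.* By duality, it suffices to prove $|||w|||_1\lesssim\log L\,|||f|||_1$ when
$$-\partial_tv=\nabla^-(aw+f),\qquad w=\nabla v,\qquad v(t_0)=0.$$

*Step 1. An approximate corrector.* The function $n=(\hat u^{p+\eta}-\hat u^p)/\eta\ge0$ solves $\partial_tn=\Delta(\tilde an)$, where $\tilde a$ is the difference quotient of $V$. Note that $|a-\tilde a|\lesssim1\wedge\eta n$.

Since $\mathbb E[\tilde an]\in[\Lambda^{-1},\Lambda]$, a deterministic bi-Lipschitz time change lets us assume $\mathbb E[\tilde an]=1$. Put $\phi=\mathsf I_\ell n$ and $\Sigma=\mathsf I_\ell(\tilde an)$. By (B.1),
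$$\partial_t\phi=\Delta\Sigma,\quad\nabla\phi=n-1+O(\eta),\quad\nabla\Sigma=\tilde an-1+O(\eta),\quad|\phi|+|\Sigma|\lesssim\eta R.$$

We recall Meyers' argument [Mey63]. On discrete circles, the operator $\Delta(\partial_t-\Delta)^{-1}$ has norm at most $1$ on space-time $L^2$. It is uniformly bounded on space-time $L^4$, because symmetric Markov semigroups have maximal $L^q$-regularity for $1<q<\infty$ [Lam87]. Interpolation and a Neumann series then give $q\in(2,4)$, depending only on $\Lambda$, such that solutions of $\partial_ty=\Delta(\tilde ay+f_1)$ with zero data satisfy $\int\sum|y|^q\lesssim\int\sum|f_1|^q$.

Let $\chi$ be a parabolic cut-off at scale $R$. Then
$$\partial_t(\chi\phi)=\nabla^-\big(\tilde a\nabla(\chi\phi)+O(1)\big)+f_0,\qquad f_0=\phi\,\partial_t\chi-\nabla^-\chi\,\nabla^-\Sigma,$$
and $\sum_x|f_0|\lesssim1$. On a circle of length comparable to $R$ containing the support, $f_0$ is thus a spatial constant plus $\nabla^-O(1)$. Since $\phi(0)=0$, Meyers' estimate bounds the average of $n^q$ over every box. Consequently
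$$|n|_Q\lesssim1,\qquad|(a-\tilde a)n|_Q\lesssim\eta^c,\qquad c=(q-2)/2.$$

*Step 2. Replacing the flux.* We use oscillating test functions [Tar09]. For $z=(t,x)$ let $Q_z^N=[t,t+N^2R^2]\times[x-NR,x+NR]$. Let $\langle\cdot\rangle(z)$ be the average against a smooth bump $\zeta$ at scale $R$ supported in $Q^1_z$. We have
$$(a-1)w=w(\nabla\Sigma-a\nabla\phi)+w(a-\tilde a)n+O(\eta|w|).$$
Testing $\partial_t(v\phi)=v\Delta\Sigma-\phi\nabla^-(aw+f)$ against $\zeta$ gives
$$\langle w(\nabla\Sigma-a\nabla\phi)\rangle=\int\sum\Big(v\phi\,\partial_t\zeta+aw\phi_+\nabla\zeta+\Sigma\,\nabla^-(v_+\nabla\zeta)+f\nabla(\zeta\phi)\Big).$$

Here we may subtract from $v$ a smooth spatial average $v_z$ taken at the final time of $Q^1_z$. This constant vanishes if the box extends beyond $t_0$. The spatial Poincaré inequality and the equation give
$$|v-v_z|_{Q^1_z}\lesssim R\big(|w|_{Q^1_z}+|f|_{Q^1_z}\big).\tag{B.2}$$
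Hence $J=\langle(a-1)w+f\rangle$ satisfies $|J(z)|\lesssim\eta^c|w|_{Q^1_z}+|f|_{Q^1_z}$.

*Step 3. Absorption.* The average $\bar v=\langle v\rangle$ solves $-\partial_t\bar v=\Delta\bar v+\nabla^-J$. The second difference of the discrete heat kernel is $O((1+\sqrt t+|x|)^{-3})$. Therefore
$$\sum_Q\sup_Q\big(|\nabla\bar v|+|J|\big)\lesssim\log L\,\big(\eta^c|||w|||_1+|||f|||_1\big).\tag{B.3}$$

Apply Caccioppoli's inequality on $Q_z^N$ and write $v=\bar v+(v-\bar v)$. We bound $v-\bar v$ by (B.2), and the oscillation of $\bar v$ by the analogue of (B.2) at scale $NR$. With $C$ independent of $N$,
$$|w|_{Q_z^N}\le\frac CN|w|_{Q_z^{3N}}+C\sup_{Q_z^{3N}}\big(|\nabla\bar v|+|J|\big)+C|f|_{Q_z^{3N}}.$$
Sum over a covering by boxes $Q_z^N$ with bounded overlap, and fix $N$ large enough to absorb the first term. Then $|||w|||_1$ is bounded by a constant times the right-hand side of (B.3). Since $\eta^c\log L\to0$, the claim follows. ∎

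## Appendix C. Kernel estimates

Let $P(t,x;s,y)$, for $s\le t$ and $x,y\in\mathbb Z$, be the fundamental solution of $\mathcal L$. It is the law at time $s$ of a walk $X$ run backwards in time from $(t,x)$. The walk jumps from $y$ to $y+1$ at rate $(a+\theta b)(y)$, and from $y+1$ to $y$ at rate $(a-\theta b)(y)$. Set
$$\Gamma_i=(a+\theta b)M^i+\big((a-\theta b)M^i\big)_-.$$
The process $\psi(s,X_s)$ is a martingale with quadratic variation rate $\Gamma_2$.

As a function of $(s,y)$, the kernel solves the adjoint equation. Solutions of that equation, whether summable or periodic, satisfy
$$-\frac d{ds}\|P\|_2^2\le-c\|\nabla P\|_2^2+C\theta^2\|P\|_2^2.\tag{C.1}$$
Gradients of solutions to $\mathcal Lv=0$ solve $\partial_tw=\Delta(aw)+\theta\nabla\mathsf S(bw)$. This is the forward equation of another nearest-neighbour walk with rates $a\pm\theta b$, so it preserves order. Finally, define
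$$\|f\|_*=\sup_s\max_{|I|\le L}\frac{\|f(s)\|_{\ell^2(I)}}{1+|I|^{1/2}(1+s)^{-1/4}}.$$

**Lemma C.1.** *Suppose that $M+M^{-1}\lessapprox1$ on $[0,t_0]$, where $t_0\le T$. Let $0\le s\le t\le t_0$ and $\ell=\sqrt{1+t-s}$.*

*(a) One has $|\psi(s,X_s)-\psi(t,x)|\lessapprox\ell$, except with probability $\lesssim e^{-L^\kappa}$.*

*(b) If $\mathcal Lv=0$ on $\mathbb Z$, then $\|\nabla v(t)\|_\infty\lessapprox\|\nabla v(s)\|_\infty\wedge\ell^{-1}\|v(s)\|_\infty$.*

*(c) One has $\int_s^t\|P(t,x;s',\cdot)\|_2^2\,ds'\lessapprox\ell$.*

*(d) If $\mathcal Lv=\sigma*k$ and $v(0)=0$, then $\|\nabla v(t)\|_2\lessapprox1$.*

*(e) If $\mathcal Lv=\nabla^-f_1+\theta f_0$ with periodic sources and $v(0)=0$, then with $f=|f_0|+|f_1|$,*
$$\|v\|_\infty\lessapprox\theta T\|f\|_\infty,\qquad\|v\|_\infty\lessapprox\tau^{1/4}\sqrt T\|f\|_*,\qquad\|\mathsf A\nabla v\|_\infty\lessapprox\tau^{1/4}\|f\|_*.$$

*Proof.* Let $A^{-1}\le M\le A$, with $A\lessapprox1$.

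(a) The martingale has bounded jump rates and jumps of size at most $A$. Its increment divided by $A\ell$ therefore has bounded exponential moments.

(b) The first bound follows by comparing $\nabla v$ with multiples of $M$. For the second, run walks from $x$ and $x+1$ independently until they meet. Their distance in the coordinate $\psi$ is a non-negative martingale which starts at a value at most $A$ and has quadratic variation rate $\gtrsim A^{-2}$.

It reaches $\ell$ with probability at most $A/\ell$. By optional stopping, the expected time until it leaves $(0,\ell)$ is $\lesssim A^3(\ell+A)$. So the walks have not met by time $s$ with probability $\lesssim A^4/\ell$.

(c) Independent walks from the same point cannot cross without meeting. Hence
$$2\int_s^t\sum_yP^2\,\Gamma_1=\mathbf E|\psi(s,X_s)-\psi(s,X_s')|\lesssim A\ell,$$
and $\Gamma_1\gtrsim A^{-1}$.

(d) For $y=\nabla v/M$, the forward equation gives
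$$\frac d{dt}\sum My^2\le-\frac cA\|\nabla y\|_2^2+2\sum y\,\nabla(\sigma*k)\le CA\|k\|_2^2.$$

(e) Consider lags $t-s\in[n^2,4n^2]$ with $n$ dyadic, and treat lags below $1$ together with $n=1$. By (c) and (C.1), the space-time $L^2$ norm of $|\nabla P|+\theta P$ on this window is $\mathcal O(n^{-1/2}+\theta n^{1/2})$.

By (a), at each time $P$ is carried by an interval of length $\mathcal O(n)$, up to negligible mass. On the union of these intervals, $f$ has $L^2$ norm $\lessapprox n^{3/2}\|f\|_\infty\wedge n\|f\|_*$. Summing over dyadic scales, a source acting during a time $\lesssim n^2$ produces at the end of that period a solution bounded by
$$\mathcal O(1+\theta n)\big(n\|f\|_\infty\wedge n^{1/2}\|f\|_*\big).\tag{C.2}$$
Taking $n=\sqrt T$ gives the first two estimates.

For the third, apply (C.2) to the part of the source with lags in $[n^2,4n^2]$, at time $t-n^2$. By (b), this part contributes $\mathcal O(n^{-1/2}+\theta n^{1/2})\|f\|_*$ to $\mathsf A\nabla v(t)$ when $n\ge r$. When $n\le r$, it contributes $\mathcal O(n^{1/2}/r)\|f\|_*$ by the maximum principle. The sum is $\mathcal O(r^{-1/2}+\tau^{1/4})\|f\|_*$, as required. ∎
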